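\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\newcommand\la{\lambda}
\newcommand\ga{\gamma}
\newcommand\ka{\kappa}
\newcommand\BC{\mathbf C}
\newcommand\BZ{\mathbf Z}
\newcommand\Ba{\mathbf a}
\newcommand\BU{\mathbf U}
\newcommand\Bmu{\boldsymbol\mu}
\newcommand\Bnu{\boldsymbol\nu}
\newcommand\SP{\mathscr P}
\newcommand\SQ{\mathscr Q}
\newcommand\SO{\mathscr O}
\newcommand\SN{\mathscr N}
\newcommand\SI{\mathscr I}
\newcommand\SJ{\mathscr J}
\newcommand\SF{\mathscr F}
\newcommand\SD{\mathscr D}
\newcommand\SV{\mathscr V}
\newcommand\SB{\mathscr B}
\newcommand\Fg{\mathfrak g}
\newcommand\Ft{\mathfrak t}
\newcommand\Fm{\mathfrak m}
\newcommand\Fo{\mathfrak o}
\newcommand\Gr{\operatorname{Gr}}
\newcommand\diag{\operatorname{diag}}
\newcommand\wt{\widetilde}
\newcommand\ol{\overline}
\newcommand\iv{^{-1}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
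\def\para#1{\par\medskip\textbf{#1}\addtocounter{thm}{1}}
\def\remark#1{\par\medskip\noindent\textbf{Remark #1}\addtocounter{thm}{1}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\begin{center}
{\bf Kostka functions and diagonal nilpotent matrices\\ in classical Lie algebras}
\end{center}
\title{}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a symplectic or an orthogonal group. We determine the scheme-theoretic
intersection of a Cartan subalgebra with the closure of an arbitrary nilpotent
$G$-orbit. We give explicit generators of its ideal, and express the graded character
of its coordinate ring by Kostka functions of type $B_n$. This solves for these groups
a problem of Kostant, which De Concini and Procesi solved for $GL_n$.
We also obtain Tanisaki type presentations for the cohomology rings of exotic Springer
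fibres, and for their analogues associated to the complex reflection groups $G(r,1,n)$.
\end{abstract}

\maketitle

\begin{center}
{\sc Introduction}
\end{center}
\par\bigskip

In 1981, De Concini and Procesi [DP] solved the following problem of Kostant for $GL_n$.
Let $G$ be a complex reductive group, $\Ft$ a Cartan subalgebra of its Lie algebra, and
$W$ the Weyl group. The closure of a nilpotent orbit meets $\Ft$ only at the origin, but
the coordinate ring of the scheme-theoretic intersection is a non-trivial graded
$W$-algebra. The problem is to describe this algebra. For the orbit of Jordan type $\la$
in $\mathfrak{gl}_n$, they proved that the algebra $A_\la$ is the cohomology ring of the
Springer fibre of the dual type $\la^t$, confirming a conjecture of Kraft [Kr].
Thus its graded character is given by modified Kostka polynomials,
\begin{equation*}
\tag{0.1}
\sum_{i\ge 0}\langle A^i_\la,\chi^\nu\rangle t^i=\wt K_{\nu,\la^t}(t).
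\end{equation*}
Tanisaki [T] then found simple generators for the ideal of $A_\la$.

For the other classical groups, the answer has been known only for special orbits.
Tanisaki [T] treated certain orbits in $\mathfrak{sp}_{2n}$, and it is known that the
direct analogue of the theorem fails in general (see also Carrell [C]). The problem has
returned in connection with Hikita's conjecture, and further families of orbits were
studied by Hoang, Krylov and Matvieiev [HKM], [H]. To our knowledge, no description
valid for all orbits has been given.

On the other hand, Shoji [S1], [S2] introduced Kostka functions
$K^{\pm}_{\Bnu,\Bmu}(t)$ associated to $G(r,1,n)$, which are indexed by the set
$\SP_{n,r}$ of $r$-partitions of $n$. Their relation to geometry was studied in [AH],
[S3], [FI], [S4]. For each $\Bmu$, the annihilator $I_{\Bmu}$ of the Specht polynomials
of shape $\Bmu$ defines a graded algebra $R_{\Bmu}=\BC[y_1,\dots,y_n]/I_{\Bmu}$.
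For $r=2$, Kato [K2] proved that $R_{\Bmu}$ is the cohomology ring of an exotic Springer
fibre, and that its graded character is given by Kostka functions.

In this paper, we solve Kostant's problem for $G=Sp(V)$ and $G=O(V)$ in terms of these
algebras. Put $k=0$ in the first case and $k=1$ in the second. Let $X$ be a nilpotent
element of Jordan type $\la$. The Jordan type of $X^2$ on $X^kV$ has the form
$\ka\cup\ka$. Write the eigenvalues of $\Ft$ as $\pm y_1,\dots,\pm y_n$ (and $0$ if
$\dim V$ is odd). We show (Theorem 4.2) that the ideal of $A_\la$ in $\BC[\Ft]$ is
generated by the elementary symmetric polynomials in $y_1^2,\dots,y_n^2$ and by
\begin{equation*}
\tag{0.2}
\begin{aligned}
&y_{B'}\,h_j(B;y^2) && (B'\subset B,\quad 2j+|B'|+|B|>\la_1+\dots+\la_{|B|}),\\
&y_B^k\,h_j(B;y^2) && (j+|B|>\ka_1+\dots+\ka_{|B|}).
\end{aligned}
\end{equation*}
Here $B$ is a non-empty subset of $\{1,\dots,n\}$, $y_B=\prod_{i\in B}y_i$, and
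$h_j(B;y^2)$ is the complete symmetric polynomial in the $y_i^2$ ($i\in B$). Moreover
this ideal equals $\bigcap_{\Bmu\in\SQ_\la}I_{\Bmu}$ for an explicit set $\SQ_\la$ of
bipartitions. It follows that the graded character of $A_\la$ is an explicit integral
combination of Kostka functions (Corollary 4.8), which is the analogue of (0.1).
We do not treat exceptional groups, nor the two $SO_{2n}$-orbits inside a very even
$O_{2n}$-orbit separately.

On the way we find generators of $I_{\Bmu}$ for every $r$ (Corollary 3.4). This gives a
presentation of the cohomology ring of every exotic Springer fibre, and of the subring
generated by Chern classes in the cohomology of every Springer fibre of type $B$ or $C$
(Corollary 3.5).

The main tool is Theorem 2.3. It says that a subscheme of the affine Grassmannian of
$GL_n$ is reduced if it is defined by bounding the poles of minors by a real concave
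function. Such schemes are reducible in general. The case of a single spherical Schubert
variety is due to Weyman [W] for nilpotent matrices, and to Kamnitzer, Muthiah, Weekes
and Yacobi [KMWY]. Our proof follows the pattern of standard monomial theory, in that
we impose one equation at a time and use a lifting lemma of Deodhar type. The passage to
diagonal matrices in Section 3 is in the spirit of Broer [B] and Zhu [Z]. Finally, the
construction of Kraft and Procesi [KP] shows that there are no relations beyond (0.2).

\par\bigskip
\section{Review on Kostka functions and Specht polynomials}

\para{1.1.}
Put $[n]=\{1,\dots,n\}$ and $m_+=\max(m,0)$. For a partition $\alpha$, put
$\alpha[b]=\alpha_1+\dots+\alpha_b$. For partitions $\alpha,\beta$ of any sizes, we write
$\alpha\sqsubseteq\beta$ if $\alpha[b]\le\beta[b]$ for all $b$. This is equivalent to
$\sum_j(\alpha_j-p)_+\le\sum_j(\beta_j-p)_+$ for all $p\ge0$.

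Let $\Bmu=(\mu^{(1)},\dots,\mu^{(r)})\in\SP_{n,r}$. To each column of height $m$ of
$\mu^{(k)}$ we attach the integer $r(m-1)+k$. These integers form a partition
$\ell=\ell(\Bmu)$. In this way $\SP_{n,r}$ is identified with the set of partitions
$\ell$ such that $\sum_j\lceil\ell_j/r\rceil=n$. For $p\ge0$, put
\begin{equation*}
\ell^{[p]}=\bigl(\lceil(\ell_j-p)/r\rceil_+\bigr)_{j\ge1},\qquad N_p(\Bmu)=|\ell^{[p]}|.
\end{equation*}
Then we have
\begin{equation*}
\tag{1.1.1}
\sum_j(\ell_j-p)_+=N_p+\dots+N_{p+r-1},\qquad \sum_j(\ell^{[k]}_j-u)_+=N_{k+ru}.
\end{equation*}
The number $n-N_p(\Bmu)$ is the sum of the first $p$ terms of the sequence
$\mu^{(1)}_1,\dots,\mu^{(r)}_1,\mu^{(1)}_2,\dots$. Hence the partial order of [S3, 1.2]
is given by
\begin{equation*}
\Bnu\ge\Bmu\iff N_p(\Bnu)\le N_p(\Bmu)\ \text{ for all } p.
\end{equation*}
A subset $\SQ\subset\SP_{n,r}$ is called an upper set if $\Bnu\ge\Bmu\in\SQ$ implies
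$\Bnu\in\SQ$.

\para{1.2.}
The group $W=S_n\ltimes(\BZ/r\BZ)^n$ acts on $P=\BC[y_1,\dots,y_n]$. Let $\Fm$ be the
ideal generated by the elementary symmetric polynomials $e_1,\dots,e_n$ in
$y_1^r,\dots,y_n^r$. We let $P$ act on itself by contraction, namely
$y^u\circ y^v=y^{v-u}$ if $v-u\in\BZ^n_{\ge0}$, and $y^u\circ y^v=0$ otherwise.

For $l=r(m-1)+k$ with $1\le k\le r$, and for $C\subset[n]$ with $|C|=m$, put
\begin{equation*}
D_l(C)=y_C^{k-1}\prod_{i<i'\text{ in }C}(y_i^r-y_{i'}^r).
\end{equation*}
Let $R_l(C)$ be the quotient of $\BC[y_i\mid i\in C]$ by the annihilator of $D_l(C)$.
In this ring we have
\begin{equation*}
\tag{1.2.1}
\prod_{i\in C}(z-y_i^r)=z^m,\qquad y_C^k=0,
\end{equation*}
where $z$ is an indeterminate. The first relation holds because there is no non-zero
alternating polynomial of degree smaller than that of the Vandermonde determinant.

The Specht polynomials of shape $\Bmu$ are the products $\prod_jD_{\ell_j}(C_j)$, where
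$(C_j)$ runs over the set partitions of $[n]$ with $|C_j|=\lceil\ell_j/r\rceil$. They
span the irreducible $W$-module $\chi^{\Bmu}$, and this is its unique occurrence of lowest
degree in $P$ ([ATY]). Let $I_{\Bmu}$ be their common annihilator, and put
$R_{\Bmu}=P/I_{\Bmu}$. Thus
\begin{equation*}
\tag{1.2.2}
I_{\Bmu}=\bigcap_{(C_j)}\operatorname{Ker}\Bigl(P\to\bigotimes_jR_{\ell_j}(C_j)\Bigr).
\end{equation*}
All monomials of a Specht polynomial have the same multiset of exponents. So one obtains
the same ideal by using differentiation instead of contraction. For
$\SQ\subset\SP_{n,r}$, put $I_{\SQ}=\bigcap_{\Bmu\in\SQ}I_{\Bmu}$.

Let $\wt K^{\pm}_{\Bnu,\Bmu}(t)$ be the modified Kostka functions ([S3, 1.4]). For $r=2$
they do not depend on the sign, which we then omit. The following result was conjectured
by Shoji [S2]; see [K3] for general $r$. We use it only to interpret our results.

\begin{thm}[{[K2]}]
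Assume that $r=2$. Then $R_{\Bmu}$ is isomorphic to the cohomology ring of the exotic
Springer fibre attached to $\chi^{\Bmu}$, and
$\sum_i\langle R^i_{\Bmu},\chi^{\Bnu}\rangle t^i=\wt K_{\Bnu,\Bmu}(t)$.
\end{thm}

\para{1.4.}
Let $\BU=\bigoplus_{k\in\BZ/r\BZ}U_k$ be a graded space with a nilpotent operator $y$ of
degree $-1$, that is, a nilpotent representation of the cyclic quiver. Assume that
$\dim U_0=n$. The ring $P$ acts on $\BU^{\otimes n}$, with $y_i$ acting on the $i$-th
factor. For $g\in P$, let
\begin{equation*}
\phi_{\BU}(g):\BU^{\otimes n}\to\textstyle\bigwedge^nU_0
\end{equation*}
be the action of $g$, followed by the projection to $U_0^{\otimes n}$ and the exterior
product. For $\Bmu\in\SP_{n,r}$, put $\BU_{\Bmu}=\bigoplus_j\BC[y]w_j$, where $w_j$ has
degree $\ell_j-1$ and annihilator $(y^{\ell_j})$. These are exactly the $\BU$ with
$\operatorname{Ker}y\subset U_0$. For $0\le k<r$, the map $y^p:U_{k+p}\to U_k$ of
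$\BU_{\Bmu}$ has rank $N_{k+p}(\Bmu)$.

\begin{lem}
\begin{enumerate}
\item For $\BU=\BU_{\Bmu}$, we have $\phi_{\BU}(g)=0$ if and only if $g\in I_{\Bmu}$.
\item If $\Bnu\ge\Bmu$, then $I_{\Bmu}\subset I_{\Bnu}$.
\end{enumerate}
\end{lem}

\begin{proof}
The $P$-module $\BU^{\otimes n}$ is generated by the tensors
$w_{j(1)}\otimes\dots\otimes w_{j(n)}$. Put $C_j=\{i\mid j(i)=j\}$. The value of
$\phi_{\BU}(g)$ on such a tensor is zero unless $|C_j|=\lceil\ell_j/r\rceil$ for all $j$.
In that case it is, up to a fixed non-zero factor, the constant term of
$g\circ\prod_jD_{\ell_j}(C_j)$. Applying this to all multiples of $g$, we obtain (i).

For (ii), add to $\BU_{\Bnu}$ one-dimensional summands of non-zero degree, so that it has
the same dimension vector as $\BU_{\Bmu}$. This does not affect the vanishing of
$\phi(g)$. Every path has on this representation a rank at most equal to its rank on
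$\BU_{\Bmu}$. By the rank criterion for nilpotent representations of the cyclic quiver
([Ke]), it lies in the closure of the orbit of $\BU_{\Bmu}$. Now (ii) follows from (i).
\end{proof}

\para{1.6.}
For $B\subset[n]$, let $h_j(B;y)$ and $h_j(B;y^r)$ be the complete symmetric polynomials
in the $y_i$, resp.\ the $y_i^r$, with $i\in B$. For partitions $\ka,\la$ and $0\le k<r$,
we define upper sets
\begin{equation*}
\SQ_k(\ka)=\{\Bmu\mid\ell(\Bmu)^{[k]}\sqsubseteq\ka\},\qquad
\SQ_*(\la)=\{\Bmu\mid\ell(\Bmu)\sqsubseteq\la\},
\end{equation*}
and $W$-stable ideals of $P$,
\begin{align*}
J_k(\ka)&=\bigl(\,y_B^k\,h_j(B;y^r)\ \bigm|\ j+|B|>\ka[|B|]\,\bigr),\\
J_*(\la)&=\bigl(\,y^{\Ba}\,h_j(B;y^r)\ \bigm|\ rj+|\Ba|+|B|>\la[|B|]\,\bigr).
\end{align*}
Here $B\ne\emptyset$, $j\ge0$, and $\Ba$ runs over $\{0,\dots,r-1\}^B$. By decomposing
with respect to $(\BZ/r\BZ)^n$, we see that $J_*(\la)$ is the smallest $W$-stable ideal
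containing all the $h_d(B;y)$ with $d+|B|>\la[|B|]$.

\begin{lem}
We have $\Fm+J_k(\ka)\subset I_{\SQ_k(\ka)}$ and $\Fm+J_*(\la)\subset I_{\SQ_*(\la)}$.
\end{lem}

\begin{proof}
By (1.2.1), $\Fm\subset I_{\Bmu}$ for every $\Bmu$. Consider a single ring $R_l(C)$ with
$|C|=m$. Let $\emptyset\ne B\subset C$, and let $a$ be the smallest entry of
$\Ba\in\{0,\dots,r-1\}^B$. By (1.2.1), $h_j(B;y^r)$ is, up to sign, the $j$-th elementary
symmetric polynomial in the $y_i^r$ with $i\in C-B$. Hence $y^{\Ba}h_j(B;y^r)$ vanishes
for $j>m-|B|$, and is divisible by $y_C^a$ for $j=m-|B|$. So if it is non-zero, then
\begin{equation*}
\tag{1.7.1}
j+|B|\le\lceil(l-a)/r\rceil.
\end{equation*}
Since $|\Ba|\le a+(r-1)(|B|-1)$, this also gives
\begin{equation*}
\tag{1.7.2}
rj+|\Ba|+|B|\le l.
\end{equation*}
Now expand $h_j(B;y^r)$ in $\bigotimes_iR_{\ell_i}(C_i)$ as a sum of products of
polynomials $h_{j_i}(B\cap C_i;y^r)$. At most $|B|$ of the sets $C_i$ meet $B$. Summing
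(1.7.1) or (1.7.2) over these sets, we see that every term of a generator vanishes.
The lemma follows from (1.2.2).
\end{proof}

\par\bigskip
\section{Rank varieties in the affine Grassmannian}

\para{2.1.}
Put $\Fo=\BC[[z]]$. Let $\Gr$ be the affine Grassmannian of $\Fo$-lattices in
$\BC((z))^n$, and let $e_1,\dots,e_n$ now denote the standard basis. For $q=un+i$ with
$u\in\BZ$ and $i\in[n]$, put $v_q=z^{-u-1}e_i$. Let $L_q$ be the lattice spanned by the
$v_{q'}$ with $q'\le q$, so that $L_0=\Fo^n$. Let $\mathbf I$ be the Iwahori subgroup
stabilizing all the $L_q$.

The $\mathbf I$-orbits in $\Gr$ are represented by the lattices
$L^\ga=\bigoplus_iz^{-\ga_i}\Fo e_i$ with $\ga\in\BZ^n$. Put
$S_\ga=\{q\mid v_q\in L^\ga\}$. For $L\in\mathbf IL^\ga$ we have
\begin{equation*}
\dim(L+L_q)/L_q=\#\{q'\in S_\ga\mid q'>q\},
\end{equation*}
and we denote this number by $M_\ga(q)$. The closure order is given by
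$\delta\le\ga$ if and only if $|\delta|=|\ga|$ and $M_\delta(q)\le M_\ga(q)$ for all $q$,
where $|\ga|=\sum\ga_i$.

We also use the variety $\SF$ of pairs $(L',L)$ with $zL\subset L'\subset L$ and
$\dim L/L'=b$. Its $\mathbf I$-orbits are represented by pairs $(L^{\delta'},L^\delta)$,
and the closure order is the componentwise order. The following facts on Schubert
varieties in $\Gr$ and in $\SF$ are consequences of Frobenius splitting
(see [Ku, VIII], [F], [BK, 1.2, 1.6]). Unions carry the reduced structure.
\par\medskip
(a) Schubert varieties are normal.
\par
(b) The scheme-theoretic intersection of two finite unions of Schubert varieties is reduced.
\par
(c) If $Y\subset Y'$ are such unions, every section of an ample line bundle on $Y$ extends
to $Y'$. (Here the bundle is ample on the ambient flag variety.)

\para{2.2.}
Let $\Gr^+$ be the Schubert variety of lattices $L\supset L_0$ with $\dim L/L_0=n$.
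Let $\rho:\{0,\dots,n\}\to\mathbf R$ be a concave function with $\rho(0)=0$, and let
$\eta\in\mathbf R^n$ satisfy $\eta_1\le\dots\le\eta_n\le\eta_1+1$. For $B\subset[n]$, put
$\eta(B)=\sum_{i\in B}\eta_i$ and $e_B=\bigwedge_{i\in B}e_i$. Let
$E_b\subset\bigwedge^b\BC((z))^n$ be the lattice spanned by the $z^{-m}e_B$ such that
$|B|=b$ and $m+\eta(B)\le\rho(b)$. It is $\mathbf I$-stable by the assumption on $\eta$.

We define $X(\rho,\eta)$ as the closed subscheme of $\Gr^+$ given by the conditions
$\bigwedge^bL\subset E_b$ for $1\le b\le n$. It is $\mathbf I$-stable, and a point
$L^\ga\in\Gr^+$ lies in it if and only if
\begin{equation*}
\tag{2.2.1}
\ga(B)+\eta(B)\le\rho(|B|)\quad\text{for all }B\subset[n].
\end{equation*}

\begin{thm}
The scheme $X(\rho,\eta)$ is reduced.
\end{thm}

The proof occupies the remainder of this section. We begin with a combinatorial lemma.
A finite set $S\subset\BZ_{>0}$ is called stable if $q\in S$ and $q>n$ imply $q-n\in S$.
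We write $S\le T$ if $|S\cap(q,\infty)|\le|T\cap(q,\infty)|$ for all $q\ge0$.

\begin{lem}
Let $S$ be stable, let $\mathscr R\subset\BZ_{>0}$ be a union of residue classes modulo
$n$, and let $w\ge0$. If the family of stable sets $T\subset\mathscr R$ with $|T|=w$ and
$T\ge S$ is non-empty, then it has a least element.
\end{lem}

\begin{proof}
Put $A(q)=w-|S\cap(q,\infty)|$. Members $T$ of the family satisfy
$|T\cap[1,q]|\le A(q)$. We construct a set $E$ by induction on $q$. Call $q$ free if
$q\in\mathscr R$, and either $q\le n$ or $q-n\in E$. We put $q$ in $E$ if $q$ is free and
$|E\cap[1,q-1]|<A(q)$. Then $E$ is a stable subset of $\mathscr R$, and
$d(q)=A(q)-|E\cap[1,q]|$ is non-negative. A free $q$ with $d(q)>0$ belongs to $E$.
It is enough to show that
\begin{equation*}
\tag{2.4.1}
|T\cap[1,q]|\le|E\cap[1,q]|
\end{equation*}
for every member $T$ and every $q$. First we note the following.
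\par\medskip\noindent
(2.4.2) \ Let $h$ be a multiple of $n$, and $0<h\le u\le v$. Assume that
$d(u)=d(v-h)=0$, and that every $q\in(u,v]$ with $q-h\in E$ is free. Then $d(v)=0$.
\par\medskip
In fact, we may replace $u$ by the last zero of $d$ in $[u,v]$. Then all free points of
$(u,v]$ lie in $E$, and
\begin{equation*}
|S\cap(u,v]|\le|S\cap(u-h,v-h]|\le|E\cap(u-h,v-h]|\le|E\cap(u,v]|.
\end{equation*}
The middle inequality holds since $d(v-h)\le d(u-h)$. Hence $d(v)\le d(u)=0$.
In particular, taking $h=n$ and $v=u+n$, we see that $d(u)=0$ implies $d(u+n)=0$ for
$u\ge n$.

Let $q$ be the smallest integer for which (2.4.1) fails. Then $q\in T-E$ and $d(q)>0$.
Thus $q\in\mathscr R$ is not free, and $q=\beta+mn$ with $\beta\in[n]$ and $m\ge1$.
By the last remark,
\begin{equation*}
\tag{2.4.3}
d(\beta+jn)>0\qquad(1\le j\le m).
\end{equation*}
If $\beta\in E$, then (2.4.3) shows successively that $\beta+n,\dots,q\in E$, which is
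false. Hence $\beta\notin E$, and $d(\beta)=0$ since $\beta$ is free.

We claim that $\alpha+mn\in E$ for every $\alpha\in E\cap[1,\beta]$. Otherwise let
$\alpha$ be the largest exception, and take the least $j$ with $\alpha+jn\notin E$. This
point is free, so $d(\alpha+jn)=0$. By the maximality of $\alpha$, (2.4.2) applies with
$h=jn$, $u=\alpha+jn$ and $v=\beta+jn$. It gives $d(\beta+jn)=0$, contrary to (2.4.3).
The claim implies that
\begin{equation*}
|T\cap(mn,q]|\le|T\cap[1,\beta]|\le|E\cap[1,\beta]|\le|E\cap(mn,q]|.
\end{equation*}
Adding (2.4.1) for $mn$, we obtain (2.4.1) for $q$. This is a contradiction.
\end{proof}

\para{2.5.}
We reduce the theorem to a single step. Put $\rho_\tau(b)=\rho(b)+\tau b(2n-b)$, which
is strictly concave for $\tau>0$. The lattices $E_b$ do not change if we replace $\rho$
by $\rho_{\tau_0}$ with $\tau_0>0$ small, and then move $\eta$ by a much smaller amount.
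So we may assume that $\eta_1<\dots<\eta_n<\eta_1+1$, and that for each $\tau$ at most
one pair $(B,m)$ with $B\ne\emptyset$ satisfies
\begin{equation*}
\tag{2.5.1}
m+\eta(B)=\rho_\tau(|B|).
\end{equation*}
For large $\tau$ we have $X(\rho_\tau,\eta)=\Gr^+$. As $\tau$ decreases to $\tau_0$, the
scheme changes only at the finitely many values for which (2.5.1) has a solution.

Fix such a value $\tau$ with its pair $(B,m)$, put $b=|B|$, and assume that
$X=X(\rho_\tau,\eta)$ is reduced. Let $\SV$ be the vector bundle on $X$ with fibres
$L/zL$. Since $\bigwedge^bL\subset E_b$ on $X$, the coefficient of $z^{-m}e_B$ defines
an $\mathbf I$-semi-invariant map
\begin{equation*}
\psi:\textstyle\bigwedge^b\SV\to\mathcal O_X.
\end{equation*}
For slightly smaller $\tau$, our scheme is the zero scheme of $\psi$. So we have to show
that this zero scheme is reduced. The set where $\psi\ne0$ is the union of the orbits
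$\mathbf IL^\ga$ with $\ga$ in
\begin{equation*}
\Gamma=\{\ga\mid L^\ga\in X,\ \ga(B)=m\}.
\end{equation*}

\para{2.6.}
Let $\ga\in\Gamma$, $i\in B$ and $j\notin B$. By (2.2.1), (2.5.1) and strict concavity,
\begin{equation*}
\ga_i+\eta_i\ge\rho_\tau(b)-\rho_\tau(b-1)>\rho_\tau(b+1)-\rho_\tau(b)\ge\ga_j+\eta_j.
\end{equation*}
The number $u+1+\eta_i$ is an increasing function of $q=un+i$. Call $q$ a $B$-position
if $i\in B$. It follows that there is an integer $q_0$, independent of $\ga\in\Gamma$,
such that
\begin{equation*}
\tag{2.6.1}
S_\ga\cap(q_0,q_0+n]\ \text{ is the set of $B$-positions in }(q_0,q_0+n].
\end{equation*}
Let $\wt\Gamma\supset\Gamma$ be the set of all $\ga\in\BZ^n$ satisfying $|\ga|=n$,
$\ga(B)=m$ and (2.6.1). For $\ga\in\wt\Gamma$, define $\ga^-$ by subtracting $1$ from
$\ga_i$ for each $i\in B$. Then
\begin{equation*}
\tag{2.6.2}
M_\ga(q)=
\begin{cases}
M_{\ga^-}(q)+b&\text{ if }q\le q_0,\\
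\text{a number independent of }\ga&\text{ if }q_0\le q\le q_0+n,\\
M_{\ga^-}(q-n)&\text{ if }q\ge q_0+n.
\end{cases}
\end{equation*}
For $\ga\in\Gamma$, let $\wt X_\ga\subset\SF$ be the closure of the $\mathbf I$-orbit of
$(L^{\ga^-},L^\ga)$.

\begin{lem}
For $\ga_1,\ga_2\in\Gamma$, the intersection $\wt X_{\ga_1}\cap\wt X_{\ga_2}$ is a union
of varieties $\wt X_\ga$ with $\ga\in\Gamma$.
\end{lem}

\begin{proof}
Let $(L^{\delta'},L^\delta)$ lie in the intersection. We show first that, among the
$\ga^-$ with $\ga\in\wt\Gamma$ and $\ga^-\ge\delta'$, there is a least one.

An element $\ga^-$ is determined by the two sets $S_{\ga^-}\cap(q_0,\infty)$ and
$(-\infty,q_0]-S_{\ga^-}$. We move them into $\BZ_{>0}$ by $q\mapsto q-q_0$ and by
$q\mapsto q_0+1-q$, respectively. The first becomes an arbitrary stable set of a fixed
size, coming from $B$-positions. The second becomes an arbitrary stable set of a fixed
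size, coming from the other positions. We have
\begin{equation*}
M_{\ga^-}(q)=|\ga^-|-q+\#\{q'\le q\mid q'\notin S_{\ga^-}\},
\end{equation*}
and similarly for $\delta'$. Hence $\ga^-\ge\delta'$ means that each of the two sets is
$\ge$ the corresponding set for $\delta'$. Lemma 2.4, applied twice, gives the least
element $\ga^-$.

We have $\ga^-\le\ga_i^-$ for $i=1,2$. So $\ga\le\ga_i$ by (2.6.2), and $\ga\in\Gamma$.
Since $zL^\delta\subset L^{\delta'}\subset L^\delta$, we have
$M_\delta(q)\le M_{\delta'}(q)+b$ and $M_\delta(q)\le M_{\delta'}(q-n)$. By (2.6.2),
these give $M_\delta(q)\le M_\ga(q)$ for $q\le q_0$ and for $q\ge q_0+n$. In the middle
range we have $M_\delta(q)\le M_{\ga_1}(q)=M_\ga(q)$. Thus $\delta\le\ga$, and
$(L^{\delta'},L^\delta)\in\wt X_\ga\subset\wt X_{\ga_1}\cap\wt X_{\ga_2}$.
\end{proof}

\para{2.8.}
Let $\pi:\SF_X\to X$ be the restriction to $X$ of the map $(L',L)\mapsto L$. It is the
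Grassmann bundle of rank $b$ quotients of $\SV$. The line bundle $\SD=\det(L/L')$ is
relatively ample, and $\pi_*\SD=\bigwedge^b\SV$. Put
$\wt X=\bigcup_{\ga\in\Gamma}\wt X_\ga$.

At the point $(L^{\ga^-},L^\ga)$, the map $\psi$ factors through the quotient $\SD$ of
$\bigwedge^b\SV$. This condition is closed and $\mathbf I$-stable, so it holds on all of
$\wt X$. We obtain a semi-invariant section $\sigma$ of $\SD\iv$ on $\wt X$. It vanishes
exactly where $\psi$ does, and it is non-zero on the open orbit of each $\wt X_\ga$.

We claim that $\sigma$ vanishes to order at most one along each Schubert divisor of
$\wt X_\ga$. By Chevalley's formula, this order is, up to sign, the weight of a real
coroot on the fibre of $\SD$ at $(L^{\ga^-},L^\ga)$. That fibre is spanned by
$\bigwedge_{i\in B}z^{-\ga_i}e_i$. A real coroot acts with weight $1$ on one of the
spaces $\BC((z))e_i$, with weight $-1$ on another, and trivially on the rest. So the
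weight is $0$ or $\pm1$, as claimed.

Now let $\Omega\subset X$ be an affine open set, and let $f$ be a regular function on
$\Omega$ which vanishes at the zeros of $\psi$. By the claim and 2.1 (a), $f/\sigma$ is a
regular section of $\SD$ on each $\wt X_\ga\cap\pi\iv(\Omega)$. By 2.1 (b) and Lemma 2.7,
the intersection of one $\wt X_\ga$ with a union of others is reduced, and $\sigma$ is
non-zero on a dense subset of it. Hence these sections glue to a section of $\SD$ on
$\wt X\cap\pi\iv(\Omega)$.

Apply 2.1 (c) to $\wt X\subset\SF_X$ and to $\SD$ twisted by high powers of an ample
bundle on $\Gr$. It shows that $\bigwedge^b\SV\to\pi_*(\SD|_{\wt X})$ is surjective.
So $f/\sigma$ comes from a section $\xi$ of $\bigwedge^b\SV$ on $\Omega$. Then
$\psi(\xi)=f$ at all points of $\pi(\wt X)\cap\Omega$, and at the other points of
$\Omega$ both sides vanish. Since $X$ is reduced, $f=\psi(\xi)$. Thus the zero scheme
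of $\psi$ is reduced, and Theorem 2.3 is proved.

\par\bigskip
\section{Defining ideals of the rings $R_{\Bmu}$}

We return to the notation of Section 1, with $r$ arbitrary.

\begin{thm}
\begin{enumerate}
\item We have $I_{\SQ_k(\ka)}=\Fm+J_k(\ka)$ and $I_{\SQ_*(\la)}=\Fm+J_*(\la)$.
\item For any upper sets $\SQ,\SQ'$, we have $I_{\SQ\cap\SQ'}=I_{\SQ}+I_{\SQ'}$.
\end{enumerate}
\end{thm}

\para{3.2.}
All these ideals are $W$-stable. So it is enough to consider elements
$y^{\Ba}F(y_1^r,\dots,y_n^r)$, where $0\le a_1\le\dots\le a_n<r$. We fix $\Ba$, and put
\begin{equation*}
\SJ(\SQ)=\{F\in\BC[x_1,\dots,x_n]\mid y^{\Ba}F(y_1^r,\dots,y_n^r)\in I_{\SQ}\}.
\end{equation*}

Let $\SN$ be the variety of nilpotent $n\times n$ matrices. Its ideal is generated by the
coefficients of the characteristic polynomial ([Ko]). By [L], the map
$x\mapsto(z-x)\iv L_0$ identifies $\SN$ with an open subset of $\Gr^+$. For $x\in\SN$,
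denote by $e_i^*x^u$ the $i$-th row of $x^u$, and let $U_p$ be the span of the rows
$e_i^*x^u$ with $ru+a_i\ge p$. The inclusions $U_{r-1}\subset\dots\subset U_0$ and the
map $U_0\to U_{r-1}$, $w\mapsto wx$, form a nilpotent representation $\BU$ of the cyclic
quiver with $\operatorname{Ker}y\subset U_0$. By 1.4, $\BU\simeq\BU_{\Bmu(x)}$ for some
$\Bmu(x)\in\SP_{n,r}$, and $N_p(\Bmu(x))=\dim U_p$.

Assume that $x\in\mathbf IL^\ga$. The coefficient of $v_{un+i}$ in $(z-x)\iv v$ is
$e_i^*x^uv$ for $v\in\BC^n$ and $u\ge0$. Hence, for $0\le k<r$,
\begin{equation*}
\tag{3.2.1}
N_{ru+k}(\Bmu(x))=M_\ga\bigl(un+\#\{i\mid a_i<k\}\bigr).
\end{equation*}
It follows that
\begin{equation*}
\tag{3.2.2}
\text{the parts of $\ell(\Bmu(x))$ are the numbers $r(\ga_i-1)+a_i+1$ with $\ga_i\ge1$.}
\end{equation*}

For an upper set $\SQ$, put $Y(\SQ)=\{x\in\SN\mid\Bmu(x)\in\SQ\}$. By (3.2.1), this is the
intersection of $\SN$ with a union of Schubert varieties. Let
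$\SI(\SQ)\subset\BC[x_1,\dots,x_n]$ be the restriction of the ideal of $Y(\SQ)$ to the
diagonal matrices $\diag(x_1,\dots,x_n)$. By 2.1 (b),
\begin{equation*}
\tag{3.2.3}
\SI(\SQ\cap\SQ')=\SI(\SQ)+\SI(\SQ').
\end{equation*}

For $F=\sum_uF_ux_1^{u_1}\cdots x_n^{u_n}$, define a polynomial function on all
$n\times n$ matrices by
\begin{equation*}
f_F(x)=\sum_uF_u\det(e_1^*x^{u_1},\dots,e_n^*x^{u_n}).
\end{equation*}
Its restriction to the diagonal matrices is $F$. If $x\in\SN$, then $f_F(x)$ is the value
of $\phi_{\BU}(y^{\Ba}F(y^r))$ on $e_1^*\otimes\dots\otimes e_n^*$, where $e_i^*$ is
regarded as an element of $U_{a_i}$. By Lemma 1.5 (i), $f_F$ vanishes on $Y(\SQ)$ for
$F\in\SJ(\SQ)$. Thus
\begin{equation*}
\tag{3.2.4}
\SJ(\SQ)\subset\SI(\SQ).
\end{equation*}

\para{3.3.}
We now prove Theorem 3.1. The ideal of $X(\rho,\eta)\cap\SN$ in $\BC[\SN]$ is generated by
the coefficients of $z^{-m}$ in the minors of $(z-x)\iv$ with row set $B$, for
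$m+\eta(B)>\rho(|B|)$. By Theorem 2.3, this ideal is radical. On diagonal matrices, the
only non-zero minor with row set $B$ is $\sum_jh_j(B;x)z^{-j-|B|}$. So we have the
following.
\par\medskip\noindent
(3.3.1) \ If $X(\rho,\eta)\cap\SN\subset Y(\SQ)$, then $\SI(\SQ)$ is contained in the ideal
generated by the symmetric polynomials without constant term, and by the $h_j(B;x)$ with
$j+|B|+\eta(B)>\rho(|B|)$.
\par\medskip

For $\SQ=\SQ_*(\la)$, take $\eta_i=a_i/r$ and $\rho(b)=(\la[b]+(r-1)b)/r$. Then (2.2.1)
reads $\sum_{i\in B}(r(\ga_i-1)+a_i+1)\le\la[|B|]$. By (3.2.2), the hypothesis of (3.3.1)
holds. The inequality in (3.3.1) reads $rj+\sum_{i\in B}a_i+|B|>\la[|B|]$. It implies
that $y^{\Ba}h_j(B;y^r)\in J_*(\la)$.

For $\SQ=\SQ_k(\ka)$, take $\eta_i=1$ if $a_i\ge k$ and $\eta_i=0$ otherwise, and take
$\rho(b)=\ka[b]+b$. We have $\ga_i+\eta_i-1=\lceil(r(\ga_i-1)+a_i+1-k)/r\rceil$, so the
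hypothesis of (3.3.1) holds again. Put $B^+=\{i\in B\mid a_i\ge k\}$. The inequality in
(3.3.1) reads $j+|B^+|>\ka[|B|]$. Grouping the monomials by their support outside $B^+$,
we have
\begin{equation*}
h_j(B;y^r)=\sum_{B^+\subset B'\subset B}y^r_{B'-B^+}\,h_{j-|B'-B^+|}(B';y^r).
\end{equation*}
After multiplication by $y^{\Ba}$, each non-zero term is a multiple of some
$y_{B'}^kh_{j'}(B';y^r)$ with $j'+|B'|=j+|B^+|>\ka[|B'|]$. Hence
$y^{\Ba}h_j(B;y^r)\in J_k(\ka)$.

In both cases, write $J$ for the ideal $J_*(\la)$ or $J_k(\ka)$. We have shown that
$y^{\Ba}F(y^r)\in\Fm+J$ for all $F\in\SI(\SQ)$. Together with (3.2.4) and Lemma 1.7, this
proves (i). It also shows that $\SI(\SQ)=\SJ(\SQ)$ for these sets $\SQ$.

Next let $\SQ_{\Bmu}=\{\Bnu\mid\Bnu\ge\Bmu\}$ and $\ell=\ell(\Bmu)$. By (1.1.1),
\begin{equation*}
\tag{3.3.2}
\SQ_{\Bmu}=\bigcap_{0\le k<r}\SQ_k(\ell^{[k]}).
\end{equation*}
So (3.2.3) gives $\SI(\SQ_{\Bmu})=\sum_k\SJ(\SQ_k(\ell^{[k]}))\subset\SJ(\SQ_{\Bmu})$.
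For an arbitrary upper set $\SQ$, we obtain
\begin{equation*}
\SI(\SQ)\subset\bigcap_{\Bmu\in\SQ}\SI(\SQ_{\Bmu})
\subset\bigcap_{\Bmu\in\SQ}\SJ(\SQ_{\Bmu})=\SJ(\SQ).
\end{equation*}
Hence equality holds in (3.2.4), and (ii) follows from (3.2.3). The theorem is proved.

\par\medskip
By Lemma 1.5 (ii), $I_{\Bmu}=I_{\SQ_{\Bmu}}$. So (3.3.2) and Theorem 3.1 give the following
presentation. For $r=1$ it is that of Tanisaki [T]. For $r=2$ it describes the cohomology
rings of exotic Springer fibres, by Theorem 1.3.

\begin{cor}
Let $\Bmu\in\SP_{n,r}$ and $\ell=\ell(\Bmu)$. Then $I_{\Bmu}$ is generated by $\Fm$ and by
the polynomials $y_B^k\,h_j(B;y^r)$, where $0\le k<r$, $\emptyset\ne B\subset[n]$ and
\begin{equation*}
j+|B|>\sum_{i=1}^{|B|}\lceil(\ell_i-k)/r\rceil_+.
\end{equation*}
\end{cor}

\begin{cor}
Let $e$ be a nilpotent element in a Lie algebra of type $B_n$ or $C_n$, and let $\SB_e$ be
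its Springer fibre in the flag variety $\SB$. Let $\chi^{\Bmu}$ be the Springer
representation attached to $e$ and the trivial local system. Then the image of
$H^*(\SB)\to H^*(\SB_e)$ is $R_{\Bmu}$. Thus it has the presentation of Corollary 3.4,
with $r=2$.
\end{cor}

\begin{proof}
Identify $H_*(\SB)$ with the space of harmonic polynomials, on which $P$ acts by
differentiation. The kernel of $P\to H^*(\SB_e)$ is the annihilator of the image $H$ of
$H_*(\SB_e)$ in $H_*(\SB)$. By [K1], $H_*(\SB_e)$ is generated over $P$ by its top degree
part, and hence so is $H$. By [BM], the top degree part of $H$ is the occurrence of
$\chi^{\Bmu}$ of lowest degree. This is the span of the Specht polynomials.
\end{proof}

\par\bigskip
\section{Nilpotent orbits of classical groups\\ and Kostka functions}

\para{4.1.}
In this section $r=2$. Let $V$ be a space of dimension $2n$ or $2n+1$ with a
non-degenerate form, and let $G$ be its isometry group, with Lie algebra $\Fg=\Fg(V)$.
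Put $k=0$ if the form is symplectic, and $k=1$ if it is symmetric. We identify
$\BC[\Ft]$ with $P$ as in the Introduction. The normalizer of $\Ft$ in $G$ acts on $P$
through $W$.

Let $\SO_\la$ be the nilpotent $G$-orbit of Jordan type $\la$. Let $J_\la\subset P$ be the
restriction to $\Ft$ of the ideal of $\ol\SO_\la$, so that $A_\la=P/J_\la$. For
$X\in\SO_\la$, the rank of $X^p$ is $d_p(\la)=\sum_j(\la_j-p)_+$. It is even if
$p\equiv k\pmod2$. So $X^2$ has on $X^kV$ a Jordan type of the form $\ka\cup\ka$, and
$\sum_j(\ka_j-u)_+=d_{k+2u}(\la)/2$. For $\Bmu\in\SP_{n,2}$, put
\begin{equation*}
d_p(\Bmu)=
\begin{cases}
2N_p(\Bmu)&\text{ if }p\equiv k\pmod2,\\
N_p(\Bmu)+N_{p+1}(\Bmu)&\text{ otherwise,}
\end{cases}
\end{equation*}
and define
\begin{equation*}
\SQ_\la=\{\Bmu\in\SP_{n,2}\mid d_p(\Bmu)\le d_p(\la)\text{ for all }p\ge1\}.
\end{equation*}
Since $N_{p+1}\le N_p$ and $N_0=n$, (1.1.1) shows that
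$\SQ_\la=\SQ_*(\la)\cap\SQ_k(\ka)$. The following theorem is our main result.

\begin{thm}
For every nilpotent orbit $\SO_\la$ of $G=Sp(V)$ or $O(V)$, we have
\begin{equation*}
J_\la=\Fm+J_*(\la)+J_k(\ka)=\bigcap_{\Bmu\in\SQ_\la}I_{\Bmu}.
\end{equation*}
\end{thm}

\para{4.3.}
The second equality follows from Theorem 3.1. We show that $J_\la$ contains the middle
term. It contains $\Fm$, by the coefficients of the characteristic polynomial.

Let $X\in\SO_\la$. By the theory of elementary divisors, the $b\times b$ minors of
$(z-X)\iv=\sum_uX^uz^{-u-1}$ have poles of order at most $\la[b]$. Their higher
coefficients are therefore polynomials vanishing on $\ol\SO_\la$. On $\Ft$, one of these
minors is $\prod_{i\in B}(z-y_i)\iv$. Hence $h_d(B;y)\in J_\la$ for $d+|B|>\la[|B|]$.
Since $J_\la$ is $W$-stable, it contains $J_*(\la)$.

Next, the bilinear form $(X^k(z-X^2)\iv u,v)$ is skew-symmetric for all $X\in\Fg$. For
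$X\in\SO_\la$, the operator $X^k(z-X^2)\iv$ factors through the resolvent of $X^2$ on
$X^kV$. So its $2b\times2b$ minors have poles of order at most $2\ka[b]$, and the
sub-Pfaffians of size $2b$ have poles of order at most $\ka[b]$. On $\Ft$, one of these
sub-Pfaffians is $\pm\prod_{i\in B}y_i^k(z-y_i^2)\iv$. Hence $J_k(\ka)\subset J_\la$.

It remains to prove that $J_\la\subset I_{\Bmu}$ for $\Bmu\in\SQ_\la$.

\para{4.4.}
We recall the construction of Kraft and Procesi. Put $V_0=V$. Let $V_1,V_2,\dots$ be
non-degenerate spaces of dimensions $d_1,d_2,\dots$, almost all zero, such that
$V_0,V_1,V_2,\dots$ are alternately symplectic and orthogonal. Thus $V_p$ is symplectic
if and only if $p\equiv k\pmod2$. For a linear map $f$, define $f^*$ by
$(fu,v)=(u,f^*v)$. Let $Z$ be the scheme of sequences $f_p:V_{p-1}\to V_p$ ($p\ge1$)
satisfying $f_pf_p^*=f_{p+1}^*f_{p+1}$. The following is known by [KP, \S5].
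\par\medskip\noindent
(4.4.1) \ Assume that $d_p=d_p(\la)$ for all $p$. Then $Z$ is reduced, and
$(f_p)\mapsto f_1^*f_1$ is the quotient map $Z\to\ol\SO_\la$ for the product of the
isometry groups of $V_1,V_2,\dots$.
\par\medskip
Let $R$ be a commutative $\BC$-algebra and $X\in\Fg\otimes R$. We say that $X$ has a chain
of size $(d_1,d_2,\dots)$ if there are an injective homomorphism $R\to R'$ and a point
$(f_p)\in Z(R')$ with $f_1^*f_1=X$. By (4.4.1), if $X$ has a chain of size $(d_p(\la))$,
then every polynomial vanishing on $\ol\SO_\la$ vanishes at $X$.

We obtain injective homomorphisms in the following way. A ring of invariants $S^H$ of a
reductive group is a direct summand of $S$ as an $S^H$-module. So
$R\to R\otimes_{S^H}S$ is injective for every $S^H$-algebra $R$.

\begin{lem}
Let $l\ge1$ and $m=\lceil l/2\rceil$, and let $\Bmu\in\SP_{m,2}$ be given by
$\ell(\Bmu)=(l)$. Assume that $\dim V=2m$. Then the element $X\in\Ft\otimes R_l([m])$ with
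coordinates $y_1,\dots,y_m$ has a chain of size $(d_p(\Bmu))_{p\ge1}$.
\end{lem}

\begin{proof}
The sequence $(d_p(\Bmu))_{p\ge1}$ is as follows.
\begin{equation*}
\begin{array}{c|c|c}
& l=2m & l=2m-1\\ \hline
Sp & (2m-1,2m-2,\dots,1) & (2m-2,2m-2,\dots,2,2)\\
O & (2m,2m-2,2m-2,\dots,2,2) & (2m-2,2m-3,\dots,1)
\end{array}
\end{equation*}
In the cases $(Sp,2m)$ and $(O,2m-1)$, it is the rank sequence of the regular nilpotent
orbit. By (1.2.1), all the basic invariants vanish at $X$, including the Pfaffian in the
second case. By [Ko], $X$ is a point of the nilpotent variety with values in $R_l([m])$.
So the assertion follows from (4.4.1).

For the other two cases, put $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$.
We use $J$ and the identity matrix as the Gram matrices of symplectic and orthogonal
spaces. We prove two statements for $m\times m$ matrices over an arbitrary $R$.
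\par\medskip\noindent
$(O_m)$ \ If $\det(z-M\,{}^tM)=z^m$, then
$\left(\begin{smallmatrix}0&M\\-{}^tM&0\end{smallmatrix}\right)\in\mathfrak{so}_{2m}\otimes R$
has a chain of size $(2m,2m-2,2m-2,\dots,2,2)$.
\par\medskip\noindent
$(Sp_m)$ \ If $S_1,S_2$ are symmetric, $\det S_1=\det S_2=0$ and $\det(z-S_1S_2)=z^m$, then
$\diag(S_1,S_2)J\in\mathfrak{sp}_{2m}\otimes R$ has a chain of size $(2m-2,2m-2,\dots,2,2)$.
\par\medskip
The lemma follows from them by (1.2.1), on taking $M=\sqrt{-1}\,\diag(y_i)$, resp.\
$S_1=-S_2=\diag(y_i)$. The statement $(O_0)$ is trivial.

We show that $(O_{m-1})$ implies $(Sp_m)$. Let $\alpha$ be a generic $m\times(m-1)$ matrix
and $S$ a generic symmetric matrix. By the fundamental theorems of invariant theory,
$\BC[\alpha]^{O_{m-1}}=\BC[S]/(\det S)$, with $S=\alpha\,{}^t\alpha$. So, after enlarging
$R$, we can write $S_1=\alpha\,{}^t\alpha$ and $S_2=\beta\,{}^t\beta$. Put
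$T=\diag(\alpha,\beta)$ and $f_1=\sqrt{-1}\,{}^tTJ$. Then $f_1^*=-\sqrt{-1}\,T$, and
\begin{equation*}
f_1^*f_1=\diag(S_1,S_2)J,\qquad
f_1f_1^*=\begin{pmatrix}0&M\\-{}^tM&0\end{pmatrix}\quad\text{with }M={}^t\alpha\beta.
\end{equation*}
Since $z\det(z-M\,{}^tM)=\det(z-S_1S_2)$, we can continue the chain by $(O_{m-1})$.

We show that $(Sp_m)$ implies $(O_m)$. Let $\alpha,\beta$ be generic $m\times m$ matrices,
and let $GL_m$ act by $(\alpha g\iv,g\beta)$. The ring of invariants is $\BC[M]$, with
$M=\alpha\beta$. The semi-invariants of weight opposite to that of $(\det\alpha)^2$ form
the module $(\det\beta)^2\BC[M]$, and vice versa. Hence
\begin{equation*}
\Bigl(\BC[\alpha,\beta]/\bigl((\det\alpha)^2,(\det\beta)^2\bigr)\Bigr)^{GL_m}
=\BC[M]/\bigl((\det M)^2\bigr).
\end{equation*}
The hypothesis of $(O_m)$ gives $(\det M)^2=0$. So, after enlarging $R$, we can write
$M=\alpha\beta$ with $(\det\alpha)^2=(\det\beta)^2=0$. Put $f_1=\diag({}^t\alpha,\beta)$.
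Then $f_1^*={}^tf_1J$, and
\begin{equation*}
f_1^*f_1=\begin{pmatrix}0&M\\-{}^tM&0\end{pmatrix},\qquad
f_1f_1^*=\diag({}^t\alpha\alpha,\ \beta\,{}^t\beta)J.
\end{equation*}
Both diagonal blocks have determinant zero, and their product has the same characteristic
polynomial as $M\,{}^tM$. So we can continue the chain by $(Sp_m)$. The lemma is proved.
\end{proof}

\para{4.6.}
Let $\Bmu\in\SQ_\la$ and $\ell=\ell(\Bmu)$, and take a set partition $(C_j)$ as in 1.2. Put
$R=\bigotimes_jR_{\ell_j}(C_j)$, and let $X\in\Ft\otimes R$ be the element with
coordinates $y_1,\dots,y_n$. It is the orthogonal direct sum of elements as in Lemma 4.5,
and of a zero block of size one if $\dim V$ is odd.

A tensor product over $\BC$ of injective maps is injective, and $d_p(\Bmu)$ is additive
over the parts of $\ell$. Hence $X$ has a chain of size $(d_p(\Bmu))$. Since
$d_p(\Bmu)\le d_p(\la)$, we can enlarge each $V_p$ by an orthogonal summand, on which all
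the maps are zero. We obtain a chain of size $(d_p(\la))$. By 4.4, $J_\la$ maps to zero
in $R$. Thus $J_\la\subset I_{\Bmu}$ by (1.2.2), and the proof of Theorem 4.2 is complete.

\para{4.7.}
We define integers $c_\la(\Bmu)$ for $\Bmu\in\SQ_\la$ by the unitriangular system
\begin{equation*}
\sum_{\Bmu\in\SQ_\la,\ \Bmu\le\Bnu}c_\la(\Bmu)=1\qquad(\Bnu\in\SQ_\la).
\end{equation*}
The following formula is the analogue of (0.1).

\begin{cor}
For every $\la$ and every $\Bnu\in\SP_{n,2}$, we have
\begin{equation*}
\sum_{i\ge0}\langle A^i_\la,\chi^{\Bnu}\rangle t^i
=\sum_{\Bmu\in\SQ_\la}c_\la(\Bmu)\,\wt K_{\Bnu,\Bmu}(t).
\end{equation*}
If $\SQ_\la$ has a least element $\Bmu$, then $A_\la=R_{\Bmu}$ is the cohomology ring of
an exotic Springer fibre.
\end{cor}

\begin{proof}
For an upper set $\SQ$, let $\operatorname{ch}(\SQ)$ be the graded character of
$P/I_{\SQ}$. We have $I_{\SQ\cup\SQ'}=I_{\SQ}\cap I_{\SQ'}$. So Theorem 3.1 (ii) gives
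\begin{equation*}
\operatorname{ch}(\SQ\cup\SQ')+\operatorname{ch}(\SQ\cap\SQ')
=\operatorname{ch}(\SQ)+\operatorname{ch}(\SQ').
\end{equation*}
Put $\theta_{\Bmu}=\operatorname{ch}(\SQ_{\Bmu})-\operatorname{ch}(\SQ_{\Bmu}-\{\Bmu\})$.
Removing minimal elements one at a time, we see that
$\operatorname{ch}(\SQ)=\sum_{\Bmu\in\SQ}\theta_{\Bmu}$. Hence
$\operatorname{ch}(\SQ_\la)=\sum_{\Bmu}c_\la(\Bmu)\operatorname{ch}(\SQ_{\Bmu})$.
Now apply Theorem 4.2, Lemma 1.5 (ii) and Theorem 1.3.
\end{proof}

\remark{4.9.}
(i) Let $G=Sp_{2n}$, and assume that all the parts of $\la$ are even. Then $\SQ_\la$ has
the least element $\Bmu=(-,\xi)$, where $\xi$ is the dual partition of $\la/2$. So the
graded multiplicities in $A_\la$ are the single functions $\wt K_{\Bnu,(-,\xi)}(t)$.
These are the functions for which [S3, Thm.\ 3.14] gives a formula of
Lascoux--Sch\"utzenberger type.

(ii) Let $G=Sp_6$ and $\la=(3,3)$. Then $\SQ_\la$ has two minimal elements, $(11,1)$ and
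$(-,3)$, and their least common upper bound is $(1,2)$. The Hilbert series of $A_\la$ is
\begin{equation*}
(1+3t+5t^2+3t^3)+(1+t)^3-(1+3t+3t^2)=1+3t+5t^2+4t^3.
\end{equation*}
Thus $\dim A_\la=13$, although $\SO_\la$ is the Richardson orbit of a Levi subgroup whose
Weyl group has index $12$ in $W$. The discrepancy with the case of $GL_n$ is accounted
for by the second minimal element.

\par\bigskip
\end{document}
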